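\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\act}{\curvearrowright}

\begin{document}

\title[Products of minimal actions]{Products of minimal actions, the small boundary property, \\ and suprema in the Cuntz semigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the product of any two minimal actions on infinite compact metrizable spaces has the small boundary property. The groups are arbitrary countable groups, and neither freeness nor any bound on dimension is assumed. For essentially free actions of infinite amenable groups it follows that the tensor product of the two crossed products is $\Z$-stable. The proof adapts the staircase approximation with which Brown, Perera and Toms realized affine functions as ranks. The other half of their argument, a construction of suprema, answers a second question: the Cuntz semigroup $\W(A)$ is hereditary in $\Cu(A)$ for every C$^*$-algebra $A$.
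\end{abstract}

\maketitle

\section{Introduction}

A group action on a compact space has the small boundary property if the topology has a basis of sets whose boundaries are null for all invariant probability measures (\cite{LW}). This is a dynamical substitute for total disconnectedness. For free minimal actions of amenable groups it is conjectured to be equivalent to $\Z$-stability of the crossed product (see \cite{Ga}). Both properties can fail for a minimal homeomorphism (\cite{LW}, \cite{GK}). One expects these failures to disappear in a product, since a product of actions of two infinite amenable groups always has mean dimension zero.

This expectation has been confirmed in several cases. Elliott and Niu proved that the tensor product of the C$^*$-algebras of two minimal homeomorphisms of infinite spaces is $\Z$-stable (\cite{EN}). Mean dimension zero implies the small boundary property for free minimal $\mathbb{Z}^k$-actions (\cite{GLT}), and more generally for free actions with Niu's uniform Rokhlin property. Whether all free minimal actions of amenable groups have the latter property is open (see \cite{Na}). For arbitrary groups, Kerr and Li showed that a product has the small boundary property when one factor has that property and has no finite orbits (\cite{KL}). This leaves the question of whether minimality of the factors is enough. Our first main result shows that it is.

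\vspace{2mm}
\noindent
{\bf Theorem A.} {\it Let $G\act X$ and $H\act Y$ be minimal actions of countable groups on infinite compact metrizable spaces. Then $G\times H\act X\times Y$ has the small boundary property.}

\vspace{2mm}
No Rokhlin towers are used, and the theorem covers non-amenable groups and non-free actions, for which such towers need not exist. The boundaries we construct are small in a combinatorial sense which is stronger than being null. Combining this with the comparison theorem of Glasner and Liu for zero-dimensional spaces (\cite{GL}), we obtain:

\vspace{2mm}
\noindent
{\bf Theorem B.} {\it Let $G\act X$ and $H\act Y$ be minimal and essentially free actions of countably infinite amenable groups on compact metrizable spaces. Then $(\mathrm{C}(X)\rtimes G)\otimes(\mathrm{C}(Y)\rtimes H)$ is $\Z$-stable.}

\vspace{2mm}
Our starting point is the computation of the Cuntz semigroup by Brown, Perera and Toms (\cite{BPT}), which has two steps. In the first, a continuous function is replaced by the staircase formed by its superlevel sets, with an error of one step (\cite[Lemma 5.2]{BPT}). In the second, hereditary subalgebras are nested by means of unitaries, so that one can pass to a supremum (\cite[Section 4]{BPT}).

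Theorem A comes from the first step. A staircase is discontinuous along level sets, and some invariant measure may be concentrated on these. We use a different staircase over each piece of the other factor, and stagger them so that all of the offending level sets together fit into one small set. Two other sources should be credited here. Thiel recently showed that elements of small rank suffice to approximate continuous affine functions by ranks in a simple C$^*$-algebra (\cite{Th}). Staggering the boundaries of translates of a marker set is the idea behind Naryshkin's property FCSB (\cite{Na}), and Lemma \ref{lem:stair} is a version of it in which no freeness is asked of the pieces.

The second step leads to a different problem. The original Cuntz semigroup $\W(A)$ sits inside the semigroup $\Cu(A)$ of Coward, Elliott and Ivanescu (\cite{CEI}). It has been asked whether it is always {\it hereditary} there, that is, whether every element of $\Cu(A)$ lying below an element of $\W(A)$ belongs to $\W(A)$ (see \cite{ABP}, \cite{BRTTW}). This is known for algebras of stable rank one, by the results of \cite{BPT}, and for algebras with finite radius of comparison (\cite{BRTTW}). We show that doubling the matrix size supplies the unitaries which stable rank one provided in \cite{BPT}.

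\vspace{2mm}
\noindent
{\bf Theorem C.} {\it Let $A$ be any C$^*$-algebra. Then $\W(A)$ is hereditary in $\Cu(A)$. More precisely, if $a\in(A\otimes\K)_+$ is Cuntz subequivalent to an element of $\M_n(A)_+$, then $a=x^*x$ for some $x\in A\otimes\K$ with $xx^*\in\M_{2n}(A)$. In the latter statement, $2n$ cannot be replaced by $2n-1$ for any $n\geq1$.}

\vspace{2mm}
Theorems A and B are proved in Sections \ref{sec:stair} and \ref{sec:sbp}, and Theorem C in Section \ref{sec:sup}. We do not settle the general problem of whether mean dimension zero implies the small boundary property for free minimal actions of amenable groups.

\section{Preliminaries and notation}

\subsection*{Subequivalence of sets}

Groups are countable and discrete, and the spaces on which they act are compact and metrizable. Given $\Gamma\act Z$, let $M_\Gamma(Z)$ be the weak-$*$ compact set of invariant Borel probability measures. The action is {\it essentially free} if the fixed point set of each $\gamma\neq e$ is null for every $\mu\in M_\Gamma(Z)$.

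Let $C\subseteq Z$ be any subset and let $O\subseteq Z$ be open. We write $C\prec O$ if there are finitely many open sets $U_j$ covering $C$, and elements $\gamma_j\in\Gamma$, such that the sets $\gamma_jU_j$ are pairwise disjoint subsets of $O$. The action has {\it comparison} if $C\prec O$ whenever $C$ is closed, $O$ is non-empty and open, and $\mu(C)<\mu(O)$ for all $\mu\in M_\Gamma(Z)$ (cf.\ \cite{Ke}). The following facts will be used without further mention.

\begin{lem}\label{lem:basic}
Let $W$, $O$ and $O_1,\ldots,O_r$ be open subsets of $Z$.
\begin{enumerate}
\item[(i)] If $C\prec O$, then the same holds for all subsets and translates of $C$, and for some open neighbourhood of $C$.
\item[(ii)] If $C\prec W$ and $W\prec O$, then $C\prec O$.
\item[(iii)] If $C_l\prec O_l$ for each $l$ and the $O_l$ are pairwise disjoint, then $\bigcup_lC_l\prec\bigcup_lO_l$.
\item[(iv)] If $C$ is Borel and $C\prec O$, then $\mu(C)\leq\mu(O)$ for all $\mu\in M_\Gamma(Z)$.
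\end{enumerate}
\end{lem}

\begin{proof}
For (ii), let $(U_j,\gamma_j)$ and $(U_k',\gamma_k')$ witness the two relations, and move $U_j\cap\gamma_j^{-1}U_k'$ by $\gamma_k'\gamma_j$. The other statements are immediate from the definition.
\end{proof}

\subsection*{Thin sets}

Call a closed set $C\subseteq Z$ {\it thin} if $C\prec O$ for every non-empty open set $O$.

\begin{lem}\label{lem:thin}
Let $\Gamma\act Z$ be minimal, with $Z$ infinite.
\begin{enumerate}
\item[(i)] For every non-empty open $O$ and every $n$, there are a non-empty open set $V$ and $\gamma_1,\ldots,\gamma_n\in\Gamma$ such that $\gamma_1V,\ldots,\gamma_nV$ are pairwise disjoint subsets of $O$.
\item[(ii)] Closed subsets, translates and finite unions of thin sets are thin.
\item[(iii)] Thin sets are null for every $\mu\in M_\Gamma(Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
The translates of an isolated point would form an open cover of $Z$, so $Z$ has no isolated points. Hence the orbit of any $z\in Z$ meets $O$ in infinitely many points, and a small neighbourhood $V$ of $z$ satisfies (i). In particular $O$ contains any finite number of disjoint non-empty open sets, which gives (ii). Finally $\mu(V)\leq1/n$ for every invariant $\mu$, which gives (iii).
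\end{proof}

\subsection*{Cuntz semigroups}

For positive elements $a,b$ of a C$^*$-algebra, $a\precsim b$ means that $r_n^*br_n\to a$ for some sequence $(r_n)$. In that case, for each $\epsilon>0$ there is $r$ with $(a-\epsilon)_+=r^*br$ (\cite[Proposition 2.4]{Ro}). The elements $x^*x$ and $xx^*$ are always Cuntz equivalent.

The Cuntz classes of positive elements of $A\otimes\K$ form the ordered semigroup $\Cu(A)$. Those represented in some $\M_n(A)$ form the subsemigroup $\W(A)$, which carries the induced order. Every increasing sequence in $\Cu(A)$ has a supremum (\cite{CEI}).

\section{Staircases and near partitions}\label{sec:stair}

Throughout this section $G\act X$ and $H\act Y$ are minimal actions on infinite spaces. The product action on $X\times Y$ is then minimal as well. Our aim is to cut $X\times Y$ into pieces of small diameter, discarding only a set which is small in the sense of $\prec$.

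\begin{dfn}
A {\it near partition} of a space is a finite family of pairwise disjoint open sets. Its {\it remainder} is the complement of their union.
\end{dfn}

The first staircase is built from a function with small support.

\begin{lem}\label{lem:stair}
Let $V\subseteq X$ be non-empty and open. Then there are a near partition $P_1,\ldots,P_m$ of $X$, with remainder $R$, and elements $g_1,\ldots,g_m\in G$ such that
\[
P_i\subseteq g_iV\quad(1\leq i\leq m)\qquad\text{and}\qquad R\prec V.
\]
\end{lem}

\begin{proof}
Choose a continuous $w\colon X\to[0,1]$ which vanishes outside $V$ and equals $1$ on a non-empty open set. By minimality and compactness, there are $g_1,\ldots,g_m\in G$ such that the sets $g_i\{w=1\}$ cover $X$. Put $t_i=i/(m+1)$ and
\[
P_i=g_i\{w>t_i\}\setminus\bigcup_{j<i}g_j\{w\geq t_j\}.
\]
These sets are open and pairwise disjoint, and $P_i\subseteq g_iV$.

Given $x\in X$, let $i$ be the least index with $x\in g_i\{w\geq t_i\}$. Then either $x\in P_i$ or $w(g_i^{-1}x)=t_i$. Thus $R$ is covered by the open sets
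\[
U_i=g_i\left\{|w-t_i|<\tfrac{1}{2(m+1)}\right\}.
\]
The sets $g_i^{-1}U_i$ are pairwise disjoint. They lie in $V$, since $w$ is positive on each of them. Hence $R\prec V$.
\end{proof}

The number $m$ may be very large, but the bound on $R$ does not involve it. The same will be true of the next construction, in which a function on $Y$ is replaced by a different staircase over each $P_i$.

\begin{prop}\label{prop:function}
Let $f\colon Y\to\R$ be continuous, let $\epsilon>0$, and let $O\subseteq X\times Y$ be non-empty and open. Then there is a near partition of $X\times Y$, with remainder $\prec O$, on each member of which $(x,y)\mapsto f(y)$ varies by at most $\epsilon$. The same holds for continuous functions on $X$.
\end{prop}

\begin{proof}
Choose non-empty open sets $O'\subseteq X$ and $O''\subseteq Y$ with $O'\times O''\subseteq O$, and choose $h_1,\ldots,h_k\in H$ with $Y=\bigcup_lh_l^{-1}O''$. By Lemma \ref{lem:thin}, there are a non-empty open $V\subseteq X$ and $a_1,\ldots,a_{2k}\in G$ such that the sets $a_lV$ are pairwise disjoint subsets of $O'$. Define disjoint open subsets of $O$ by
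\[
O_1=\bigcup_{l=1}^{k}a_lV\times O'',\qquad O_2=\bigcup_{l=1}^{k}a_{k+l}V\times O''.
\]
Moving $V\times h_l^{-1}O''$ by $(a_l,h_l)$, respectively by $(a_{k+l},h_l)$, we see that
\begin{equation}\label{eq:two}
V\times Y\prec O_1\qquad\text{and}\qquad V\times Y\prec O_2.
\end{equation}

Apply Lemma \ref{lem:stair} to $V$, and put
\[
L_i=\epsilon\left(\mathbb{Z}+\tfrac{i}{m}\right)\subseteq\R,\qquad 1\leq i\leq m.
\]
Consider the sets $P_i\times f^{-1}(I)$, where $1\leq i\leq m$ and $I$ is a component of $\R\setminus L_i$. Since $f$ is bounded, only finitely many of them are non-empty. These form a near partition, and $f$ varies by at most $\epsilon$ on each member. The remainder is
\[
(R\times Y)\cup S,\qquad\text{where}\quad S=\bigcup_{i=1}^mP_i\times f^{-1}(L_i).
\]

From $R\prec V$ we get $R\times Y\prec V\times Y$. To deal with $S$, let $L_i'$ be the open $\epsilon/(2m)$-neighbourhood of $L_i$. The sets $L_1',\ldots,L_m'$ are pairwise disjoint. The open sets $g_iV\times f^{-1}(L_i')$ cover $S$, and $(g_i^{-1},e)$ carries the $i$th of them onto $V\times f^{-1}(L_i')$. These images are pairwise disjoint subsets of $V\times Y$, so $S\prec V\times Y$. By (\ref{eq:two}), the whole remainder is $\prec O_1\cup O_2\subseteq O$.

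The last assertion follows by exchanging the two factors.
\end{proof}

Fix a compatible metric $d$ on $X\times Y$.

\begin{cor}\label{cor:fine}
Let $\delta>0$, and let $O\subseteq X\times Y$ be non-empty and open. Then $X\times Y$ has a near partition into sets of diameter at most $\delta$ whose remainder is $\prec O$.
\end{cor}

\begin{proof}
The continuous real functions which depend on only one coordinate separate the points of $X\times Y$, and the set of pairs at distance at least $\delta$ is compact. So there are finitely many such functions $f_1,\ldots,f_r$ and an $\epsilon>0$ such that
\[
\max_l|f_l(z)-f_l(z')|\leq\epsilon\quad\Longrightarrow\quad d(z,z')<\delta.
\]
Choose pairwise disjoint non-empty open sets $O_1,\ldots,O_r\subseteq O$, and apply Proposition \ref{prop:function} to $f_l$, $\epsilon$ and $O_l$ for each $l$. Take all intersections consisting of one member from each of the $r$ near partitions. These intersections have diameter at most $\delta$. Their remainder is the union of the $r$ remainders, and so is $\prec O$.
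\end{proof}

\section{Small boundaries and $\Z$-stability}\label{sec:sbp}

In this section we prove Theorems A and B. By Lemma \ref{lem:thin}(iii), the following statement contains Theorem A.

\begin{thm}\label{thm:thin}
Let $G\act X$ and $H\act Y$ be minimal actions on infinite spaces. Then $X\times Y$ has a basis of open sets whose boundaries are thin for the action of $G\times H$.
\end{thm}

\begin{proof}
Write $Z=X\times Y$. For a non-empty open set $O\subseteq Z$, put
\[
\mathcal{G}_O=\{F\in\mathrm{C}(Z,\R)\mid F^{-1}(0)\prec O\}.
\]
If $F\in\mathcal{G}_O$, then $F^{-1}(0)$ has an open neighbourhood $W\prec O$, and $|F|$ is bounded away from zero on $Z\setminus W$. Hence $\mathcal{G}_O$ is open in the uniform norm.

We claim that $\mathcal{G}_O$ is dense. Let $F\in\mathrm{C}(Z,\R)$ and $\epsilon>0$ be given. By Corollary \ref{cor:fine} and uniform continuity, there is a near partition $Q_1,\ldots,Q_n$ such that $F$ varies by at most $\epsilon$ on each $Q_j$, and such that the remainder lies in an open set $W\prec O$. The sets
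\[
K_j=Q_j\setminus W=Z\setminus\Big(W\cup\bigcup_{l\neq j}Q_l\Big)
\]
are closed and pairwise disjoint, and their union is $Z\setminus W$. Choose non-zero real numbers $c_j$ with $|c_j-F|\leq2\epsilon$ on $Q_j$. By Tietze's theorem there is $F'\in\mathrm{C}(Z,\R)$ with $\|F'\|\leq2\epsilon$ and $F'=c_j-F$ on $K_j$ for each $j$. The zeros of $F+F'$ lie in $W$, so $F+F'\in\mathcal{G}_O$. This proves the claim.

Let $O$ run through a countable basis of non-empty open sets. Baire's theorem shows that the functions with thin zero set are dense in $\mathrm{C}(Z,\R)$.

Now let $U$ be an open neighbourhood of a point $z$. Choose $F_0\in\mathrm{C}(Z,\R)$ with $F_0(z)=1$ and $F_0=-1$ outside $U$, and choose $F$ with thin zero set and $\|F-F_0\|<1$. Then $z\in\{F>0\}\subseteq U$, and the boundary of $\{F>0\}$ is contained in $F^{-1}(0)$.
\end{proof}

\begin{rem}{\rm
Both spaces must be infinite. If $Y$ is finite, then the product has the small boundary property only if $G\act X$ does, as one sees by restricting to a slice $X\times\{y\}$.}
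\end{rem}

For Theorem B we need two results from the literature.

\begin{thm}[Glasner--Liu, \cite{GL}]\label{thm:GL}
Every action of a countably infinite amenable group on a non-empty compact zero-dimensional space has comparison. No minimality or freeness is required.
\end{thm}

\begin{thm}[\cite{Ke}, \cite{KS}, \cite{GGGKN}]\label{thm:Zst}
Let $\Gamma\act Z$ be a minimal and essentially free action of a countably infinite amenable group. If it has the small boundary property and comparison, then $\mathrm{C}(Z)\rtimes\Gamma$ is $\Z$-stable.
\end{thm}

The free case of Theorem \ref{thm:Zst} is due to Kerr and Szab\'o (\cite{KS}), building on \cite{Ke}, and the extension to essentially free actions is in \cite{GGGKN}. The next proof follows the way in which Kerr and Szab\'o pass from zero-dimensional to finite-dimensional spaces.

\begin{prop}\label{prop:comp}
Let $\Gamma\act Z$ be a minimal action of an amenable group on an infinite space. If $Z$ has a basis of open sets with thin boundaries, then the action has comparison.
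\end{prop}

\begin{proof}
Let $\mathcal{B}$ be the algebra of subsets of $Z$ generated by the translates of a countable basis of such sets. By Lemma \ref{lem:thin}(ii), every member of $\mathcal{B}$ has thin boundary. Let $\widetilde Z$ be the Stone space of $\mathcal{B}$, and let $\widetilde E\subseteq\widetilde Z$ be the clopen set corresponding to $E\in\mathcal{B}$.

Since $\mathcal{B}$ contains a basis, each ultrafilter $\omega\in\widetilde Z$ determines a unique point $\pi(\omega)\in\bigcap_{E\in\omega}\overline E$. The map $\pi$ is continuous and equivariant, and
\[
\pi^{-1}(\mathrm{int}\,E)\subseteq\widetilde E\subseteq\pi^{-1}(\overline E),\qquad E\in\mathcal{B}.
\]
Thin sets are null, so
\begin{equation}\label{eq:push}
\nu(\widetilde E)=(\pi_*\nu)(E),\qquad\nu\in M_\Gamma(\widetilde Z),\ E\in\mathcal{B}.
\end{equation}

Let $C$ be closed and $O$ open, with $\mu(C)<\mu(O)$ for all $\mu\in M_\Gamma(Z)$. Choose a decreasing sequence of open sets $E_n\in\mathcal{B}$ containing $C$ with $\bigcap_n\overline{E_n}=C$. Choose also an increasing sequence of open sets $F_n\in\mathcal{B}$ with union $O$. The functions
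\[
\mu\mapsto\mu(F_n)-\mu(\overline{E_n})
\]
are lower semicontinuous, and they increase to a strictly positive function on the compact set $M_\Gamma(Z)$. Hence, for some $n$, the $n$th function is bounded below by a constant $\kappa>0$.

By Lemma \ref{lem:thin}(i) there is a non-empty open set $O_0\in\mathcal{B}$, contained in $O$, with $\mu(O_0)<\kappa$ for all invariant $\mu$. Put $F=F_n\setminus O_0$. Then $\mu(E_n)<\mu(F)$ for all invariant $\mu$.

By (\ref{eq:push}) and Theorem \ref{thm:GL}, we have $\widetilde{E_n}\prec\widetilde F$. Refine a witnessing cover to a clopen partition of $\widetilde{E_n}$. This gives a partition $E_n=\bigsqcup_jD_j$ with $D_j\in\mathcal{B}$, and elements $\gamma_j\in\Gamma$ such that the sets $\gamma_jD_j$ are pairwise disjoint subsets of $F$.

The set $C$ is covered by the interiors of the $D_j$ together with the thin set $\bigcup_j\partial D_j$. The interiors are moved disjointly into $F$ by the $\gamma_j$, and the thin set is $\prec O_0$. Since $F$ and $O_0$ are disjoint subsets of $O$, we conclude that $C\prec O$.
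\end{proof}

\begin{proof}[Proof of Theorem B]
An essentially free action of an infinite amenable group cannot take place on a finite set, so $X$ and $Y$ are infinite. The product action is minimal. It is also essentially free, because the marginals of an invariant measure are invariant and the fixed point set of $(g,h)$ is the product of those of $g$ and $h$.

By Theorem \ref{thm:thin} and Proposition \ref{prop:comp}, the product action has the small boundary property and comparison. Theorem \ref{thm:Zst} now applies to
\[
\mathrm{C}(X\times Y)\rtimes(G\times H)\cong(\mathrm{C}(X)\rtimes G)\otimes(\mathrm{C}(Y)\rtimes H).\qedhere
\]
\end{proof}

\begin{rem}{\rm
This tensor product is simple, unital, nuclear and finite. Its Cuntz semigroup is therefore recovered from its Elliott invariant by \cite[Theorem A]{BPT}, although strict comparison may fail in both factors.}
\end{rem}

\section{Bounded suprema without stable rank one}\label{sec:sup}

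We turn to Theorem C. The plan is that of \cite[Lemma 4.3]{BPT}: embed the cut-downs of $a$ one at a time, and correct each embedding by a unitary so that it extends the earlier ones. Our unitaries are Halmos dilations. That a contraction dilates to a unitary $2\times2$ matrix is classical. The point is that every correction can be made inside the same $2\times2$ matrix algebra, so the size is doubled only once.

\begin{thm}\label{thm:double}
Let $D$ be a C$^*$-algebra, and let $a,b\in D_+$ satisfy $a\precsim b$. Then there are $x_1,x_2\in\overline{bD}$ with $x_1^*x_1+x_2^*x_2=a$.
\end{thm}

\begin{proof}
We regard closed right ideals of $D$ as Hilbert $D$-modules with inner product $\langle\xi,\eta\rangle=\xi^*\eta$. By an {\it isometry} we mean a module map which preserves inner products; it need not be adjointable. Put $E=\overline{bD}$ and $B=\overline{bDb}$, and for $n\geq0$ put
\[
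a_n=(a-2^{-n})_+,\qquad H_n=\overline{a_nD}.
\]
The $H_n$ increase, and their union is dense in $\overline{aD}$. Write $a_n=r_n^*br_n$. The formula $a_n^{1/2}d\mapsto b^{1/2}r_nd$ defines an isometry $v_n\colon H_n\to E$.

Fix $n\geq1$. Let $f\colon[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,2^{-n}]$ and to $1$ on $[2^{-n+1},\infty)$, and put $e=f(a)$. Then $e\in H_n$, and $e\xi=\xi$ for all $\xi\in H_{n-1}$. The element
\[
z=v_n(e)\,v_{n+1}(e)^*
\]
is a contraction in $B$. For $\xi\in H_{n-1}$ we have
\[
z\,v_{n+1}(\xi)=v_n(e)\langle e,\xi\rangle=v_n(e\xi)=v_n(\xi),
\]
and in the same way $z^*v_n(\xi)=v_{n+1}(\xi)$. Thus $1-z^*z$ annihilates $v_{n+1}(H_{n-1})$, and so does its square root.

The matrix
\[
u_n=\begin{pmatrix}z&(1-zz^*)^{1/2}\\(1-z^*z)^{1/2}&-z^*\end{pmatrix}
\]
is a unitary over the unitization of $B$. It acts on $E\oplus E$ by left multiplication, and
\begin{equation}\label{eq:match}
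u_n\begin{pmatrix}v_{n+1}(\xi)\\0\end{pmatrix}=\begin{pmatrix}v_n(\xi)\\0\end{pmatrix},\qquad\xi\in H_{n-1}.
\end{equation}

For $n\geq1$ define an isometry $w_n\colon H_n\to E\oplus E$ by
\[
w_n(\xi)=u_1\cdots u_{n-1}\begin{pmatrix}v_n(\xi)\\0\end{pmatrix}.
\]
By (\ref{eq:match}), $w_{n+1}$ and $w_n$ agree on $H_{n-1}$. So on each $H_k$ the sequence $(w_n)_{n>k}$ is constant. These maps define an isometry on $\bigcup_kH_k$, which extends to an isometry $w\colon\overline{aD}\to E\oplus E$. Let $x_1,x_2$ be the coordinates of $w(a^{1/2})$. Then $x_1^*x_1+x_2^*x_2=\langle a^{1/2},a^{1/2}\rangle=a$.
\end{proof}

To see that two copies are needed, we use a phantom vector bundle, that is, a non-trivial bundle which is trivial on every compact set.

\begin{prop}\label{prop:sharp}
For each $n\geq1$ there are a unital commutative C$^*$-algebra $A$ and an element $a\in(A\otimes\K)_+$ with $a\precsim1_{\M_n(A)}$ and the following property: if $a=x^*x$ and $xx^*\in\M_m(A)$, then $m\geq2n$.
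\end{prop}

\begin{proof}
Let $T$ be the mapping telescope of a sequence of self-maps of $S^{2n-1}$ of degrees $2,3,4,\ldots$. This is a locally finite CW complex of dimension $2n$. Its only non-zero reduced homology group is $H_{2n-1}(T)=\mathbb{Q}$. So its only non-zero reduced integral cohomology group is
\[
H^{2n}(T)=\mathrm{Ext}(\mathbb{Q},\mathbb{Z}),
\]
which is a non-zero rational vector space. Since $\dim T=2n$, there is a map $\phi\colon T\to S^{2n}$ which is non-zero on $H^{2n}$.

By Bott periodicity, $S^{2n}$ carries a complex vector bundle of rank $n$ with non-zero $n$th Chern class. Let $\zeta$ be its pullback along $\phi$. Then $c_n(\zeta)\neq0$, because $H^{2n}(T)$ is torsion-free. Every compact subset of $T$ lies in a finite subtelescope. Such a subtelescope is homotopy equivalent to $S^{2n-1}$, so $\phi$ is null-homotopic on it. Thus $\zeta$ is trivial on compact sets.

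Represent $\zeta$ by a continuous projection-valued function $p\colon T\to\M_N(\mathbb{C})$, pulled back from the sphere. Choose $h\in\mathrm{C}_0(T)$ with $h>0$ everywhere. Let $A$ be the unitization of $\mathrm{C}_0(T)$, and put $a=hp\in\M_N(A)$.

For $\epsilon>0$, the element $(a-\epsilon)_+=(h-\epsilon)_+p$ has compact support. Over this support we can write $p=s^*s$, with $s$ a continuous function into the $n\times N$ matrices. Extend $y=(h-\epsilon)_+^{1/2}s$ by zero. Then $y^*y=(a-\epsilon)_+$ and $yy^*\in\M_n(A)$. Since $\epsilon$ was arbitrary, $a\precsim1_{\M_n(A)}$.

Suppose that $a=x^*x$ with $xx^*\in\M_m(A)$. Over $T$, the function $h^{-1/2}x$ embeds $\zeta$ in the trivial bundle of rank $m$. Let $\zeta'$ be the complementary bundle, which has rank $m-n$. The Whitney sum formula gives $c_n(\zeta')=-c_n(\zeta)\neq0$. Hence $m-n\geq n$.
\end{proof}

\begin{proof}[Proof of Theorem C]
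Let $a\precsim b$ with $b\in\M_n(A)_+$, and apply Theorem \ref{thm:double} in $D=A\otimes\K$. The first $n$ rows of $x_1$ and of $x_2$ contain all of their non-zero entries. Let $x\in D$ be the matrix obtained by placing these $n$ rows of $x_2$ below those of $x_1$. Then $x^*x=a$ and $xx^*\in\M_{2n}(A)$. In particular, the class of $a$ lies in $\W(A)$. The last assertion is Proposition \ref{prop:sharp}.
\end{proof}

Proposition \ref{prop:sharp} concerns factorizations of $a$ itself. We make no claim about the least matrix size needed to represent the Cuntz class of $a$.

Finally, Theorem C removes the hypothesis of stable rank one from the existence statement in \cite[Theorem 4.4]{BPT}.

\begin{cor}
Let $A$ be any C$^*$-algebra. Every increasing sequence in $\W(A)$ which is bounded in $\W(A)$ has a supremum there, and this is also its supremum in $\Cu(A)$.
\end{cor}

\begin{proof}
The supremum in $\Cu(A)$ lies below an element of $\W(A)$, so it belongs to $\W(A)$ by Theorem C.
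\end{proof}

\end{document}
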